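\documentclass[a4paper,12pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{ex}[defi]{Example}
\newtheorem{rem}[defi]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\PF}{\mathrm{PF}}
\newcommand{\LT}{\mathcal{L}}
\newcommand{\MT}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}

\title{Pólya frequency functions of finite order and\\ polynomial ensembles of derivative type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We parametrize the Pólya frequency functions of every fixed finite order, and with them all polynomial ensembles of additive or multiplicative derivative type. Apart from some explicit convolutions of exponential densities, the functions of order $n+1$ are in bijection with triples consisting of an arbitrary integrable log-concave function and two ordered lists of $n$ decay rates with prescribed sums. The log-concave function is the $n\times n$ Hankel determinant of derivatives, and the rates extend the parameters in Schoenberg's theorem for infinite order. No smoothness is assumed. In particular, for every finite order, the compactly supported Pólya frequency functions are in bijection with the compactly supported log-concave functions. The proof rests on a maximum principle for a Toda system. We also prove the converse of the closure theorems that led to the notion of derivative type: the product of two independent invariant polynomial ensembles is a polynomial ensemble only if one factor is of derivative type, and the same holds for sums in the presence of an exponential moment.
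\end{abstract}

\section{Introduction}

The eigenvalues of a sum, or the singular values of a product, of independent random matrices rarely have a density that can be written down. A series of exceptions has been found in recent years, starting from products of Ginibre matrices \cite{AKW} and of truncated unitary matrices \cite{KKS}. Kuijlaars and Stivigny \cite{KS} isolated the structure that such examples share. Throughout, $N\geq 2$ and $\Delta(\vec{x})=\prod_{j<k}(x_k-x_j)$.

\begin{defi}
Let $v_1,\dots,v_N:\R\to\R$ have absolutely convergent moments of order $0,\dots,N-1$. A probability density on $\R^N$ of the form
$$ \frac{1}{Z}\,\Delta(\vec{x})\det[v_j(x_k)]_{j,k=1}^N,\qquad Z\in\R_{\neq 0},$$
is called the ($N$-point) polynomial ensemble associated with $v_1,\dots,v_N$.
\end{defi}

Kieburg and Kösters \cite{KK}, for products, and Kuijlaars and Román \cite{KR}, for sums, then found subclasses that act on all polynomial ensembles. We use the regularity conventions of Wolfs \cite{Wolfs}.

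\begin{defi}\label{DT_def}
A polynomial ensemble is of additive derivative type with weight $\om\in C^{N-2}(\R)$ if $\om^{(N-2)}$ is locally absolutely continuous and
$$\text{span}\{v_1,\dots,v_N\}=\text{span}\{\om,\om',\dots,\om^{(N-1)}\}.$$
Multiplicative derivative type is defined in the same way on $\R_{>0}$, with $x\frac{d}{dx}$ in place of $\frac{d}{dx}$.
\end{defi}

If the eigenvalues of two independent unitarily invariant Hermitian matrices follow polynomial ensembles, one of which is of additive derivative type, then the eigenvalues of the sum follow a polynomial ensemble \cite{KR}. The same holds for squared singular values, products of bi-unitarily invariant matrices and multiplicative derivative type \cite{KK}. We refer to \cite{CZ} for recent work on the associated correlation kernels. Two questions remain: which weights occur, and whether derivative type is needed for the closure property.
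\medbreak

Förster, Kieburg and Kösters \cite{FKK} showed that the first question is one of classical analysis. A sufficiently regular weight defines an $N$-point ensemble of additive derivative type exactly when it belongs to the following class. For this reason these ensembles are also called Pólya ensembles.

\begin{defi}
A measurable function $\om:\R\to\R_{\geq0}$ with $0<\int\om<\infty$ is a Pólya frequency function of order $N$ if
\begin{equation}\label{PF}
\det[\om(x_i-y_j)]_{i,j=1}^k\geq 0,\qquad x_1<\dots<x_k,\quad y_1<\dots<y_k,\quad k\leq N.
\end{equation}
We denote this class by $\PF_N$ and identify functions that agree a.e.
\end{defi}

The two extreme cases were settled by Schoenberg \cite{S51} in 1951. The class $\PF_2$ consists of the log-concave functions with finite positive integral. A function lies in $\PF_N$ for all $N$ if and only if its Laplace transform $\LT\om(s)=\int\om(x)e^{-sx}dx$ has the form
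\begin{equation}\label{SCH}
\LT\om(s)=c\,e^{\gamma s^2+\beta s}\prod_{k}\frac{e^{\lambda_k s}}{1+\lambda_k s},
\end{equation}
with $c>0$, $\gamma\geq0$, $\beta,\lambda_k\in\R$ and $0<\gamma+\sum\lambda_k^2<\infty$. The simplest of these functions will play a special role.

\begin{ex}\label{FT}
A function $\om$ is of finite type $(p,q)$, where $p+q\geq1$, if
$$\LT\om(s)=\frac{c\,e^{-x_0s}}{\prod_{k=1}^p(a_k+s)\prod_{k=1}^q(b_k-s)},\qquad c,a_k,b_k>0,\quad x_0\in\R.$$
On $(x_0,\infty)$ it is an exponential polynomial whose minimal annihilating operator is $\prod_{k\leq p}(\partial+a_k)$. On $(-\infty,x_0)$ the same holds with $\prod_{k\leq q}(\partial-b_k)$.
\end{ex}

Much less is known between the extremes. Schoenberg \cite{S55} found a zero-free strip for the Laplace transform of a compactly supported function in $\PF_N$, and showed that such functions exist. Karlin's book \cite{Karlin} contains a sufficient condition for smooth functions in terms of Wronskians, and many examples. Weinberger \cite{Wein} gave a characterization for $N=3$. Khare \cite{Khare} proved for all $N$ that, under a decay condition, it suffices to check \eqref{PF} for $k=N$. For general $N$ these results do not describe the members of $\PF_N$ in the way that \eqref{SCH} does.
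\medbreak

Both questions came up again in the work of Wolfs \cite{Wolfs}, who determined the possible forms of the multiple orthogonal polynomial ensembles of derivative type. He points to the characterization of $\PF_N$, open since \cite{S51}, as the obstacle to deciding positivity. He also translates a problem of Martínez-Finkelshtein on orthogonality of finite free convolutions into the question of when a sum or product of polynomial ensembles is a polynomial ensemble, and offers derivative type as a partial solution.

\section{Main results}\label{MAIN}

Our main goal is to describe $\PF_N$ by free parameters for each finite $N$. It is convenient to write $N=n+1$. Instead of the Laplace transform, we will use the Hankel determinants
$$\tau_k[\om]=\det\big[(-1)^j\om^{(i+j)}\big]_{i,j=0}^{k-1},\qquad \tau_0[\om]=1.$$
Thus $\tau_1[\om]=\om$ and $\tau_2[\om]=(\om')^2-\om\om''$. We also need the decay rates
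$$\kappa_\pm(f)=\lim_{x\to\infty}\frac{-\ln f(\pm x)}{x}.$$
For $f\in\PF_2$ they exist and lie in $(0,\infty]$.

\begin{defi}
Let $n\geq1$. We denote by $\DD_n$ the set of triples $(\rho,\vec{a},\vec{b})$ in which $\rho$ is a log-concave function with $0<\int\rho<\infty$ and
\begin{align*}
&0<a_1\leq\dots\leq a_n\leq\infty, && a_1+\dots+a_n=\kappa_+(\rho),\\
&0<b_1\leq\dots\leq b_n\leq\infty, && b_1+\dots+b_n=\kappa_-(\rho).
\end{align*}
We write $A_k=a_1+\dots+a_k$ and $B_k=b_1+\dots+b_k$. We denote by $\EE_n$ the set of functions of finite type $(p,q)$ with $p<n$ and $q<n$.
\end{defi}

The following is the central result of the paper. We will prove it in Section~\ref{PROOF}.

\begin{thm}\label{PARAM}
Let $n\geq1$.
\begin{itemize}
\item[$i)$] Outside at most two points, every $\om\in\PF_{n+1}\setminus\EE_n$ has $2n-2$ derivatives, the last of which is locally Lipschitz. Moreover, $\tau_k[\om]\in\PF_2$ for $1\leq k\leq n$.
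\item[$ii)$] The relations
$$\rho=\tau_n[\om],\qquad A_k=\kappa_+(\tau_k[\om]),\qquad B_k=\kappa_-(\tau_k[\om]),\qquad 1\leq k\leq n,$$
define a bijection $\om\mapsto(\rho,\vec{a},\vec{b})$ from $\PF_{n+1}\setminus\EE_n$ onto $\DD_n$.
\item[$iii)$] The inverse map is monotone: if $\rho\leq\tilde\rho$, and $A_k\geq\tilde A_k$ and $B_k\geq\tilde B_k$ for all $k$, then $\om\leq\tilde\om$.
\end{itemize}
\end{thm}

The set $\EE_n$ is contained in $\PF_{n+1}$ and is explicit, so the theorem accounts for all of $\PF_{n+1}$. The parameters combine those of the two classical cases. The function $\rho$ is the only parameter when $n=1$. The rates have the following meaning.

\begin{prop}\label{RATES}
In Theorem \ref{PARAM}, let $1\leq k<n$ and $a_k<\infty$. Then $(\partial+a_k)\cdots(\partial+a_1)\om$ is nonnegative near $+\infty$ and has decay rate $a_{k+1}$ there.
\end{prop}

In other words, $-a_{k+1}$ is the first singularity of $(s+a_1)\cdots(s+a_k)\LT\om(s)$ on the negative axis. For a function as in \eqref{SCH}, the numbers $-a_k$ and $b_k$ are therefore the first $n$ poles on either side of the origin. If there are no singularities, only $\rho$ is left.

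\begin{cor}\label{ENTIRE}
For every $n\geq1$, the map $\om\mapsto\tau_n[\om]$ is a support-preserving bijection from the functions in $\PF_{n+1}$ with an entire Laplace transform onto the functions in $\PF_2$ with an entire Laplace transform. In particular, it is a bijection between the compactly supported members of these classes.
\end{cor}

The proof also gives a necessary and sufficient test for a given function. For $f\in\PF_2$, let $J(f)$ be the interior of the support of $f$. We always use the version of $f$ that is continuous on $J(f)$ and zero elsewhere.

\begin{defi}\label{CHAIN}
A Toda chain of length $n$ is a tuple $(\tau_1,\dots,\tau_n)$ of functions in $\PF_2$ with $J(\tau_1)\supset\dots\supset J(\tau_n)$ such that, for $1\leq k<n$, the function $\tau_k$ is continuous on $\R$ and
\begin{equation}\label{TODA}
-(\ln\tau_k)''=\frac{\tau_{k-1}\tau_{k+1}}{\tau_k^2}
\end{equation}
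in the sense of distributions on $J(\tau_k)$. Here $\tau_0=1$. We say that $\tau_1$ starts the chain.
\end{defi}

\begin{thm}\label{CRIT}
A function $\om$ belongs to $\PF_{n+1}\setminus\EE_n$ if and only if it starts a Toda chain of length $n$. In that case, $\tau_k=\tau_k[\om]$ for all $k\leq n$.
\end{thm}

For smooth functions with $\tau_1[\om],\dots,\tau_{n+1}[\om]>0$ on $\R$, this is the classical criterion in \cite{Karlin}, and we will use that case in the proof. We make no claim of novelty for the case $n=2$ of Theorem \ref{CRIT}, in view of \cite{Wein}.
\medbreak

We can now list all ensembles of derivative type. This will be proven in Section~\ref{ENS}.

\begin{thm}\label{LIST}
Up to sign, the weights of the $(n+1)$-point ensembles of additive derivative type are exactly
\begin{itemize}
\item[$i)$] the functions of finite type $(p,q)$ with $\max\{p,q\}<n<p+q$,
\item[$ii)$] the functions that correspond to a triple $(\rho,\vec{a},\vec{b})\in\DD_n$ in which $\rho$ tends to zero at the right end of $J(\rho)$ if $a_1=\infty$, and at the left end if $b_1=\infty$.
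\end{itemize}
Up to sign, the weights of the $(n+1)$-point ensembles of multiplicative derivative type are exactly the functions $x^{-1}\om(\ln x)$ with $\om$ in this list and $\kappa_+(\om)>n$.
\end{thm}

In the additive setting, $\rho(x)$ is, up to a constant, the density at the scalar matrix $xI_n$ of the $n\times n$ invariant matrix with weight $\om$. Indeed, that density is proportional to $\det[\om^{(j-1)}(x_k)]/\Delta(\vec{x})$.
\medbreak

Our last result answers the second question of the introduction. Its proof, in Section~\ref{SUMS}, is independent of the rest.

\begin{thm}\label{RIGID}
Let $X_1$ and $X_2$ be independent $N\times N$ random matrices.
\begin{itemize}
\item[$i)$] Suppose that both are bi-unitarily invariant and that their squared singular values follow polynomial ensembles. Then the squared singular values of $X_1X_2$ follow a polynomial ensemble if and only if at least one of the two ensembles is of multiplicative derivative type.
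\item[$ii)$] Suppose that both are Hermitian and unitarily invariant and that their eigenvalues follow polynomial ensembles. Suppose also that, for some $\sigma\neq0$, all $2N$ associated functions are integrable against $e^{-\sigma x}$. Then the eigenvalues of $X_1+X_2$ follow a polynomial ensemble if and only if at least one of the two ensembles is of additive derivative type.
\end{itemize}
\end{thm}

The existence of a Laplace transform, as in $ii)$, is also the working assumption in \cite{Wolfs}. Under it, the partial solution in \cite[\S5]{Wolfs} is thus the complete solution of the random matrix formulation given there.

\begin{rem}
Theorem \ref{PARAM} is an analogue on the real line of a theorem of Rietsch \cite{Rietsch}, who parametrized the finite totally nonnegative unitriangular Toeplitz matrices by their corner minors. Her proof uses quantum cohomology. We treat \eqref{TODA} as an elliptic system instead. Maximum principles and sub- and supersolutions are established tools for Toda systems with this sign, see Li and Mochizuki \cite{LM} and Guest, Its and Lin \cite{GIL}, and Lemma \ref{LOWER} is an estimate of Keller--Osserman type \cite{Keller,Osserman}. Removing poles one at a time, as in Proposition \ref{RATES}, goes back to \cite{AESW}.

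The inverse map in Theorem \ref{PARAM} is obtained by solving \eqref{TODA} and is in general not given by a closed formula. We also do not turn Theorem \ref{CRIT} into explicit inequalities for the parameters of the families in \cite{Wolfs}.
\end{rem}

\section{Preliminaries}\label{PRELIM}

\subsection{Log-concave functions}

We will need the following facts on convergence.

\begin{lem}\label{LC}
Suppose that $f_j\in\PF_2$ converge a.e. to $f\in\PF_2$.
\begin{itemize}
\item[$i)$] On compact subsets of $J(f)$, the functions $\ln f_j$ converge uniformly and their slopes are bounded for large $j$. The slopes converge at each point of $J(f)$ where $\ln f$ is differentiable.
\item[$ii)$] If $0<A<\kappa_+(f)$ and $0<B<\kappa_-(f)$, there exists $C$ such that $\ln f_j(x)\leq C+\min\{-Ax,Bx\}$ for all $x$ and all large $j$.
\end{itemize}
\end{lem}
\begin{proof}
Part $i)$ is standard, see \cite[Thm. 10.8 \& 24.5]{Rock}. Fix $x_0\in J(f)$. By $i)$ and concavity, $\ln f_j(x)\leq C+C|x|$. Choose a point of convergence $R>x_0$ with $\ln f(R)<\ln f(x_0)-A(R-x_0)$. For large $j$ this inequality holds for $f_j$, and by concavity it then holds with any $x\geq R$ in place of $R$. The left side is treated in the same way.
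\end{proof}

\subsection{Hankel determinants}

For $\om\in C^{2k}$, Sylvester's determinant identity gives the well-known relation
\begin{equation}\label{SYL}
(\tau_k[\om]')^2-\tau_k[\om]\,\tau_k[\om]''=\tau_{k-1}[\om]\,\tau_{k+1}[\om].
\end{equation}
Up to sign, $\tau_k[\om]$ is the Wronskian of $\om,\dots,\om^{(k-1)}$. It therefore vanishes on any interval on which $\om$ satisfies a linear differential equation with constant coefficients of order less than $k$. In particular, $\tau_n[\om]=0$ a.e. for $\om\in\EE_n$.

\begin{prop}[Ch. 2, Thm. 2.6, \cite{Karlin}]\label{KARLIN}
If $\om\in C^\infty(\R)$ and $\tau_k[\om]>0$ on $\R$ for all $k\leq N$, then \eqref{PF} holds.
\end{prop}

Every function in $\PF_N$ is a limit of such functions. Let $G_\ep$ be the centered normal density with variance $\ep$ and write $\om_\ep=\om\ast G_\ep$.

\begin{lem}\label{SMOOTH}
If $\om\in\PF_{n+1}$, then $\tau_k[\om_\ep]$ is strictly positive and integrable for $1\leq k\leq n+1$, and $(\tau_k[\om_\ep])_{k=1}^n$ is a Toda chain.
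\end{lem}
\begin{proof}
All derivatives of $\om_\ep$ are bounded and integrable, so $\tau_k[\om_\ep]$ is integrable. With $G=G_{\ep/2}$, we have $\om_\ep(x-y)=\iint G(x-\xi)\om(\xi-\eta)G(\eta-y)\,d\xi d\eta$. Differentiating in $x$ and $y$ and applying Andréief's identity twice gives
$$\tau_k[\om_\ep](x)=c\iint\Delta(\vec\xi)\Delta(\vec\eta)\det[\om(\xi_i-\eta_j)]\prod_{i=1}^kG(x-\xi_i)G(\eta_i)\,d\vec\xi\,d\vec\eta,\qquad c>0.$$
The integrand is nonnegative. If the integral vanishes for one $x$, it vanishes for all $x$. The analytic functions $\om_\ep,\dots,\om_\ep^{(k-1)}$ would then be linearly dependent, which the Fourier transform rules out. The last claim now follows from \eqref{SYL}.
\end{proof}

Finally, we recall the link with ensembles.

\begin{prop}[Thm. 2.9, \cite{FKK}]\label{FKKTHM}
Let $\om\neq0$ have the regularity in Definition \ref{DT_def} and let $x^j\om^{(k)}\in L^1(\R)$ for $0\leq j,k<N$. Then $\om$ is the weight of an $N$-point ensemble of additive derivative type if and only if $\om$ or $-\om$ lies in $\PF_N$.
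\end{prop}

In \cite{FKK} the weight is assumed to be nonnegative and $N-1$ times differentiable. The first assumption is harmless, because $\om/\int\om$ is the density of a diagonal entry of the invariant matrix, by \eqref{HCIZ} below. The second is removed by passing to $\om_\ep$, since both properties in the proposition are preserved by convolution with $G_\ep$ and by the limit $\ep\to0$.

\section{Examples}\label{EX}

We first show that the known critical exponents can be read off from Theorem \ref{CRIT}.

\begin{ex}
Let $\phi(x)=\cos x$ on $(-\frac\pi2,\frac\pi2)$ or $\phi(x)=x$ on $\R_{>0}$. In both cases $-(\ln\phi)''=\phi^{-2}$. For $\alpha>-1$, identity \eqref{SYL} gives
$$\tau_k[\phi^\alpha e^{-ax}]=c_k\,\phi^{k(\alpha+1-k)}e^{-kax},\qquad c_k=\prod_{j=1}^{k-1}\big(j(\alpha+1-j)\big)^{k-j}.$$
Take $a=0$ in the first case and $a=1$ in the second, and extend the functions by zero. They form a Toda chain of length $n$ if and only if $\alpha\geq n-1$. Hence $\cos^\alpha x$ lies in $\PF_{n+1}$ if and only if $\alpha\geq n-1$, which is due to Schoenberg \cite{S55}. The Laguerre weight $x^\alpha e^{-x}$ lies in $\PF_{n+1}$ if and only if $\alpha\geq n-1$ or $\alpha\in\Z_{\geq0}$, see \cite{Karlin,Khare}. The additional integers come from $\EE_n$.
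\end{ex}

In Corollary \ref{ENTIRE}, the indicator function of $(-\frac\pi2,\frac\pi2)$ thus corresponds to a multiple of $\cos^{n-1}x$. The next example shows the effect of finite rates.

\begin{ex}
Let $n=2$, let $\rho$ be the indicator function of $(0,1)$ and let $a_1,b_1\in(0,\infty]$. There is a unique $t\in(0,\pi]$ with $t=\arctan(a_1/t)+\arctan(b_1/t)$. The corresponding function in $\PF_3$ is
$$\om(x)=t^{-1}\cos\big(tx-\arctan(b_1/t)\big),\qquad 0\leq x\leq1,$$
extended by $\om(0)e^{b_1x}$ to the left and by $\om(1)e^{-a_1(x-1)}$ to the right.
\end{ex}

The smoothness in Theorem \ref{PARAM} is optimal.

\begin{ex}
Let $(q_j)_{j\geq1}$ enumerate the rationals and put
$$\ln\rho(x)=-x^2-\sum_{j\geq1}2^{-j}\big(|x-q_j|-|q_j|\big).$$
Take all rates infinite. The resulting $\om\in\PF_{n+1}$ is not of class $C^{2n-1}$ on any interval, since $\rho$ is a polynomial in $\om,\dots,\om^{(2n-2)}$. By Theorem \ref{LIST}, it gives an $(n+1)$-point ensemble in both the additive and the multiplicative setting.
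\end{ex}

\section{Sums and products of polynomial ensembles}\label{SUMS}

In this section, we will prove Theorem \ref{RIGID}. The ``if'' parts are the theorems of \cite{KK,KR}. Both converses follow from the lemma below, in which we compare three-term Plücker relations.

\begin{lem}\label{PLUCKER}
Let $S$ be an open vertical strip and $L$ a vertical line in its closure. Let $f_1,\dots,f_N$ and $g_1,\dots,g_N$ be two linearly independent families of functions that are holomorphic on $S$, continuous on $S\cup L$ and real on $S\cap\R$. Suppose that there are functions $h_1,\dots,h_N$ on $L$ with
$$\det[f_j(s_k)]\,\det[g_j(s_k)]=\Delta(\vec{s})\det[h_j(s_k)],\qquad\vec{s}\in L^N.$$
Then one of the two families spans a space of the form $\text{span}\{s^{j-1}\hat\om(s)\}_{j=1}^N$ with $\hat\om$ real on $S\cap\R$.
\end{lem}
\begin{proof}
Put $\Phi=\det[f_j(s_k)]/\Delta(\vec s)$ and $\Psi=\det[g_j(s_k)]/\Delta(\vec s)$. These are symmetric and holomorphic on $S^N$. Take distinct points $s_1,\dots,s_4,z_3,\dots,z_N\in L$. For a function $F$ of $N$ variables, write $F_{ij}=F(s_i,s_j,z_3,\dots,z_N)$. Every $F$ of the form $\det[h_j(s_k)]$ satisfies
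$$F_{12}F_{34}-F_{13}F_{24}+F_{14}F_{23}=0.$$
Let $V_1,V_2,V_3\neq0$ be the three terms of this relation, with their signs, for $F=\Delta$. Put
$$\alpha_1=\Phi_{12}\Phi_{34},\qquad\alpha_2=\Phi_{13}\Phi_{24},\qquad\alpha_3=\Phi_{14}\Phi_{23},$$
and define $\beta_1,\beta_2,\beta_3$ in the same way from $\Psi$. The relations for $\Delta$, $\Delta\Phi$, $\Delta\Psi$ and $\Delta\Phi\Psi$ read
$$\sum V_i=\sum V_i\alpha_i=\sum V_i\beta_i=\sum V_i\alpha_i\beta_i=0.$$
Hence $\sum V_i(\alpha_i-\alpha_2)(\beta_i-\beta_3)=0$. Only the first term of this sum survives, so
\begin{equation}\label{ZERO}
(\alpha_1-\alpha_2)(\beta_1-\beta_3)=0.
\end{equation}
After we clear denominators, the left hand side is holomorphic on $S$ and continuous on $S\cup L$ in each variable. By the identity theorem, together with the reflection principle if $L\subset\partial S$, equation \eqref{ZERO} extends to $S^{N+2}$ one variable at a time. Therefore one of its factors vanishes identically there. The two cases are alike, so suppose that $\alpha_1=\alpha_2$.

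Choose $s_0\in S\cap\R$ at which the Wronskian of the $f_j$ is nonzero. Then $\Phi\neq0$ near $(s_0,\dots,s_0)$. Applying $\partial_{s_1}\partial_{s_2}$ to the logarithm of $\alpha_1=\alpha_2$ gives $\partial_1\partial_2\ln\Phi=0$. By symmetry, all mixed second derivatives of $\ln\Phi$ vanish. Hence $\Phi(\vec s)=c\prod_k\hat\om(s_k)$ with $\hat\om(s)=\Phi(s,s_0,\dots,s_0)$ and $c\neq0$, first locally and then on $S^N$. This means that $\det[f_j(s_k)]=c\det[s_k^{j-1}\hat\om(s_k)]$. A nonzero determinant of this kind determines the span of its $N$ functions, as one sees by fixing $s_2,\dots,s_N$ in all possible ways.
\end{proof}

\subsection{Multiplicative setting}

For an invertible matrix $X$ with squared singular values $\vec{x}$, the spherical functions of Gelfand and Naimark are
$$\varphi_{\vec s}(X)=\prod_{j=1}^{N-1}j!\ \frac{\det[x_j^{s_k-1}]}{\Delta(\vec{x})\Delta(\vec{s})}.$$
They are bounded when all $s_k$ lie on $L=\{\text{Re}\,s=\frac{N+1}{2}\}$. For independent bi-unitarily invariant matrices, they satisfy $\mathbb{E}\varphi_{\vec s}(X_1X_2)=\mathbb{E}\varphi_{\vec s}(X_1)\,\mathbb{E}\varphi_{\vec s}(X_2)$, see \cite{KK}. For a polynomial ensemble, Andréief's identity gives
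$$\mathbb{E}\varphi_{\vec s}(X)=c\,\frac{\det[\MT v_j(s_k)]}{\Delta(\vec s)},\qquad\MT v(s)=\int_0^\infty v(x)x^{s-1}dx,\quad c\neq0.$$
By the moment conditions, the $\MT v_j$ are holomorphic on $S=\{1<\text{Re}\,s<N\}$. If $X_1$, $X_2$ and $X_1X_2$ all give polynomial ensembles, Lemma \ref{PLUCKER} shows that the Mellin transforms for one of the factors span a space $\text{span}\{s^{j-1}\hat\om(s)\}_{j=1}^N$. By \cite[\S6.1]{Wolfs}, this condition is equivalent to multiplicative derivative type. This proves Theorem \ref{RIGID} $i)$.

\subsection{Additive setting}

After a reflection, we may assume that $\sigma>0$. For an invariant matrix $X$ whose eigenvalues follow a polynomial ensemble, the Harish-Chandra--Itzykson--Zuber formula and Andréief's identity give (see \cite{KR})
\begin{equation}\label{HCIZ}
\mathbb{E}\exp\Big(-\sum_{k=1}^Ns_kX_{kk}\Big)=c\,\frac{\det[\LT v_j(s_k)]}{\Delta(\vec s)},\qquad\vec{s}\in(i\R)^N,\quad c\neq0.
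\end{equation}
The left hand side is multiplicative under independent sums. We can therefore apply Lemma \ref{PLUCKER} with $L=i\R$ and $S=\{0<\text{Re}\,s<\sigma\}$. By \cite[\S6.1]{Wolfs}, its conclusion for the Laplace transforms is equivalent to additive derivative type. This proves Theorem \ref{RIGID} $ii)$.

\section{Proof of Theorem \ref{PARAM}, \ref{CRIT} \& \ref{LIST}}\label{PROOF}

We will first derive a maximum principle and some estimates for Toda chains. In Section \ref{UNI}, we show that a chain is determined by its last function and its rates. In Section \ref{EXI}, we construct a chain for each element of $\DD_n$. In Section \ref{CHAR}, we identify chains with Pólya frequency functions.
\medbreak

For a sequence $(f_k)$, write $\delta f_k=f_{k-1}-2f_k+f_{k+1}$. For a chain of length $n$, write $\om=\tau_1$, $w_k=\ln\tau_k$, $J_k=J(\tau_k)$ and $r_k=\sup J_k$. Then \eqref{TODA} reads
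$$-w_k''=e^{\delta w_k}\quad\text{on }J_k,\qquad 1\leq k<n.$$
The right hand side is locally bounded, so $w_k\in C^{1,1}_{\text{loc}}(J_k)$. Put $A_k=\kappa_+(\tau_k)$ and $A_0=0$, and let $a_k=A_k-A_{k-1}$ if $A_k<\infty$ and $a_k=\infty$ otherwise. Define $B_k$ and $b_k$ in the same way from $\kappa_-$. We call $(\tau_n,\vec a,\vec b)$ the data of the chain. The reflection $x\mapsto-x$ preserves chains and exchanges $\vec a$ and $\vec b$, so we will only discuss right ends.

\subsection{A maximum principle}\label{MAX}

We say that a family $(f_k)$ is a subsolution if $-f_k''\leq e^{\delta f_k}$, and a supersolution if $-f_k''\geq e^{\delta f_k}$, for all indices $k$ other than the first and last. Second derivatives are taken pointwise a.e. on the set where $f_k$ is finite.

\begin{lem}\label{CONVEX}
Let $I$ be an open interval. Let $(f_k)_{k=i}^l$ be a subsolution and $(g_k)_{k=i}^l$ a supersolution on $I$, with values in $[-\infty,\infty)$, such that $f_i\leq g_i$ and $f_l\leq g_l$. For $i<k<l$, suppose that
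\begin{itemize}
\item[$i)$] $f_k$ is continuous, and locally $C^{1,1}$ on $U_k=\{f_k>-\infty\}$,
\item[$ii)$] $g_k$ is concave, and finite near the closure of $U_k$ in $I$.
\end{itemize}
Let $d_k=f_k-g_k$ on $U_k$ and $d_k=-\infty$ elsewhere. Then $D=\max\{0,d_{i+1},\dots,d_{l-1}\}$ is convex on $I$.
\end{lem}
\begin{proof}
Each $d_k$ is continuous with values in $[-\infty,\infty)$, and on $U_k$ it is locally the sum of a convex function and a quadratic. Hence $D$ is locally such a sum as well, and it suffices to show that $D''\geq0$ a.e. Consider a point $x$ at which all the relevant functions have second order Taylor expansions and the differential inequalities hold. If $D(x)=0$, then $x$ is a minimum of $D$ and $D''(x)\geq0$. Otherwise $D(x)=d_k(x)$ for some $k$. At $x$ we then have $f_k=g_k+D$ and $f_{k\pm1}\leq g_{k\pm1}+D$, so that $\delta f_k\leq\delta g_k$. Since $D-d_k$ has a minimum at $x$,
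\begin{equation}\label{DPP}
D''(x)\geq d_k''(x)\geq-g_k''(x)-e^{\delta g_k(x)}\geq0.\qedhere
\end{equation}
\end{proof}

In particular, if $D$ tends to zero at both ends of $I$, then $f_k\leq g_k$ for all $k$. Our first application is an interior lower bound.

\begin{lem}\label{LOWER}
Consider a chain of length $n$. Let $0\leq i<k<l\leq n$ and $\theta=\frac{k-i}{l-i}$. Then, for all $x\in\R$ and $h>0$,
$$w_k(x)\geq(1-\theta)\min_\pm w_i(x\pm h)+\theta\min_\pm w_l(x\pm h)+(k-i)(l-k)\ln\frac{h}{2n}.$$
\end{lem}
\begin{proof}
We may assume that $x\pm h\in J_l$. On $I=(x-h,x+h)$, let
$$\gamma(y)=\ln\frac{h^2-(y-x)^2}{2nh},\qquad\text{so that}\quad-\gamma''\leq n^{-2}e^{-2\gamma}.$$
For $i\leq k\leq l$, let $f_k(y)$ be the right hand side of the claim with $\gamma(y)$ in place of $\ln\frac h{2n}$. Then $\delta f_k=-2\gamma$, so $(f_k)$ is a subsolution. By concavity, $f_i\leq w_i$ and $f_l\leq w_l$ on $I$. The other $f_k$ tend to $-\infty$ at both ends of $I$, where $w_k$ is finite. Lemma \ref{CONVEX} gives $f_k(x)\leq w_k(x)$.
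\end{proof}

\begin{lem}\label{STRUCT}
A chain of length $n$ has the following properties.
\begin{itemize}
\item[$i)$] Its data belong to $\DD_n$.
\item[$ii)$] If $A_k<\infty$, then $r_k=\infty$. If $A_k=\infty$, then $r_k=r_n$.
\item[$iii)$] Away from the endpoints of $J_n$, we have $\om\in C^{2n-2,1}_{\text{loc}}$ and $\tau_k=\tau_k[\om]$ for $k\leq n$.
\end{itemize}
\end{lem}
\begin{proof}
$i)$ Taking $h=1$ and $x\to\infty$ in Lemma \ref{LOWER} gives $A_k\leq(1-\theta)A_i+\theta A_l$. With $i=0$, this shows that there is an index $p$ such that $A_k<\infty$ exactly for $k\leq p$. With $i=k-1$ and $l=k+1$, it shows that the $a_k$ are nondecreasing. Finally, $a_1=\kappa_+(\om)>0$.

$ii)$ The first claim is clear. Suppose that $r_k>r_n$ and let $l\geq k$ be the largest index with $r_l>r_n$. By \eqref{TODA}, $w_l$ is affine on $(r_n,r_l)$. Since $\tau_l$ is continuous, $r_l=\infty$. Hence $A_l<\infty$, and so $A_k<\infty$.

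$iii)$ On $J_n$, all $w_k$ are locally Lipschitz. By \eqref{TODA} and induction on $j$, we get $w_k\in C^{2j,1}_{\text{loc}}(J_n)$ for $k\leq n-j$. This gives the smoothness of $\om$. Comparing \eqref{TODA} with \eqref{SYL} gives $\tau_k=\tau_k[\om]$ by induction on $k$. Suppose now that $r_n<\infty$. On $(r_n,\infty)$, by $ii)$, the $\tau_k$ are positive for $k\leq p$ and zero for $k>p$. The same argument shows that they are smooth there and that $\tau_k=\tau_k[\om]$ for $k\leq p+1$. Since the Wronskian $\tau_p[\om]$ has no zeros and $\tau_{p+1}[\om]=0$, the function $\om^{(p)}$ is a constant linear combination of the lower derivatives. Hence $\tau_k[\om]=0$ for all $k>p$.
\end{proof}

We also need a gradient bound. If $w\in C^{1,1}([y,z])$ satisfies $0\leq-w''\leq Me^{-2w}$, then
\begin{equation}\label{GRAD}
w'(z)^2\leq w'(y)^2+Me^{-2w(z)}.
\end{equation}
This is clear if $w'(z)\geq0$. Otherwise, let $y_1$ be the first point of $[y,z]$ with $w'(y_1)\leq0$. Then $w'(y_1)^2\leq w'(y)^2$, and we integrate $((w')^2)'\leq M(e^{-2w})'$ over $[y_1,z]$. Applying \eqref{GRAD} and its reflection from a maximum of $\tau_k$, we see that in any chain $\tau_k$ is Lipschitz on $\R$, with
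\begin{equation}\label{LIP}
\|\tau_k'\|_\infty^2\leq\|\tau_{k-1}\|_\infty\|\tau_{k+1}\|_\infty,\qquad1\leq k<n.
\end{equation}

\begin{lem}\label{LIMIT}
Let $(\tau_k^j)_{k=1}^n$ be chains with $\tau_k^j\to\tau_k\in\PF_2$ a.e. for each $k$. Then $(\tau_k)_{k=1}^n$ is a chain.
\end{lem}
\begin{proof}
The $\tau_k^j$ are uniformly bounded by Lemma \ref{LC}. By \eqref{LIP}, $\tau_k$ is then continuous for $k<n$. Lemma \ref{LOWER} with $i=0$, $l=k+1$ and small $h$ gives $J(\tau_{k+1})\subset J(\tau_k)$. Equation \eqref{TODA} passes to the limit by Lemma \ref{LC} $i)$ and dominated convergence.
\end{proof}

\subsection{Uniqueness}\label{UNI}

An infinite rate does not by itself say how fast $w_k$ decreases. The next lemma supplies the missing upper bound, which matches Lemma \ref{LOWER}.

\begin{lem}\label{UPPER}
Consider a chain with $r_n=\infty$. Let $0\leq p<n$ and suppose that $A_k=\infty$ for all $k>p$. Then, for $p<l\leq n$ and $p\leq k\leq l$,
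\begin{equation}\label{UP}
w_k(x)\leq\frac{l-k}{l-p}\,w_p(x)+\frac{k-p}{l-p}\,w_l(x)+O(\ln x),\qquad x\to\infty.
\end{equation}
\end{lem}
\begin{proof}
We use induction on $l$, the case $l=p+1$ being trivial. Let $d=l-p\geq2$ and $z_k=w_k-w_p$. Since $A_{l-1}=\infty$, the function $e^{\delta w_{l-1}}=-w_{l-1}''$ is not integrable at infinity. Hence it is at least $x^{-2}$ along some sequence $x_j\to\infty$. Along this sequence, the induction hypothesis gives
$$2z_{l-1}\leq z_l+z_{l-2}+2\ln x\leq z_l+\frac{d-2}{d-1}\,z_{l-1}+O(\ln x).$$
Thus $z_{l-1}\leq\frac{d-1}{d}z_l+O(\ln x)$. Using the induction hypothesis again, we obtain \eqref{UP} along $(x_j)$ for all $k$.

On $I=J_n\cap\R_{>0}$, let
$$g_k=\frac{l-k}{l-p}\,w_p+\frac{k-p}{l-p}\,w_l+(k-p)(l-k)\ln x,\qquad p\leq k\leq l.$$
Since $w_p$ and $w_l$ are concave, $-g_k''\geq x^{-2}=e^{\delta g_k}$ for $p<k<l$. By Lemma \ref{CONVEX}, the function $D=\max_k(w_k-g_k)$ is convex. We have shown that $D(x_j)=O(\ln x_j)$, so $D$ is nonincreasing. This proves \eqref{UP}.
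\end{proof}

In the following comparison principle we use a dilation, a standard device for solutions that blow up at the boundary of a star-shaped domain.

\begin{prop}\label{COMP}
Let $(\tau_k)$ and $(\tilde\tau_k)$ be chains of length $n$. If $\tau_n\leq\tilde\tau_n$, and $A_k\geq\tilde A_k$ and $B_k\geq\tilde B_k$ for all $k$, then $\tau_k\leq\tilde\tau_k$ for all $k$. In particular, a chain is determined by its data.
\end{prop}
\begin{proof}
If $\tilde r_k<\infty$, then $A_k=\tilde A_k=\infty$, and Lemma \ref{STRUCT} gives $r_k=r_n\leq\tilde r_n=\tilde r_k$. Hence $J_k\subset\tilde J_k$. After a translation, we may assume that $0\in\tilde J_n$. Let $M=\sup\tilde w_n-\tilde w_n(0)$ and, for $\lambda\in(0,1)$,
$$g_k(x)=\tilde w_k(\lambda x)-2k(n-k)\ln\lambda+\frac kn(1-\lambda)M,\qquad0\leq k\leq n.$$
Then $g_k$ is finite on $\lambda^{-1}\tilde J_k$, which contains the closure of $J_k$, and
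\begin{equation}\label{STRICT}
-g_k''=\lambda^{-2}e^{\delta g_k},\qquad0<k<n.
\end{equation}
Moreover, $g_0=0$, and $g_n\geq\tilde w_n\geq w_n$ because $\tilde w_n(\lambda x)\geq\lambda\tilde w_n(x)+(1-\lambda)\tilde w_n(0)$. Lemma \ref{CONVEX} with $f_k=w_k$ therefore gives a convex function $D\geq0$ on $\R$.

We claim that $D(x)=o(x)$ as $x\to\infty$. Let $p$ be the number of finite entries among $\tilde A_1,\dots,\tilde A_n$. For $k\leq p$, we have
$$w_k(x)\leq-\tilde A_kx+o(x),\qquad g_k(x)=-\lambda\tilde A_kx+o(x),$$
and thus $d_k(x)\leq o(x)$. Now let $p<k<n$, so that $A_k=\infty$. If $r_n<\infty$, then $d_k=-\infty$ beyond $r_n$ by Lemma \ref{STRUCT}. If $r_n=\infty$, then Lemma \ref{UPPER} gives, with $\theta=\frac{k-p}{n-p}$,
$$w_k(x)\leq-(1-\theta)\tilde A_px+\theta\tilde w_n(x)+o(x).$$
Since $\tilde w_n$ is eventually decreasing, $\tilde w_n(\lambda x\pm1)\geq\tilde w_n(x)$ for large $x$. Lemma \ref{LOWER} for the second chain, with $i=p$, $l=n$ and $h=1$, then gives
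$$g_k(x)\geq-(1-\theta)\lambda\tilde A_px+\theta\tilde w_n(x)+o(x).$$
Again $d_k(x)\leq o(x)$, which proves the claim.

The same holds at $-\infty$, so the convex function $D$ is constant. If the constant were positive, \eqref{DPP} and \eqref{STRICT} would give $D''>0$ a.e. on $J_n$, where all $g_k$ are finite. Hence $D=0$ and $w_k\leq g_k$. It remains to let $\lambda\to1$.
\end{proof}

\subsection{Existence}\label{EXI}

\begin{prop}\label{EXIST}
Every $(\rho,\vec a,\vec b)\in\DD_n$ is the data of a chain with $\tau_1\in\PF_{n+1}$.
\end{prop}
\begin{proof}
For $n=1$ we take $\tau_1=\rho$, so let $n\geq2$.
\medbreak

\textit{Step 1: barriers.} Suppose that $\vec a$ and $\vec b$ are finite and strictly increasing, and put $\ell_k(x)=\min\{-A_kx,B_kx\}$. For $0<k<n$, the function $e^{\delta\ell_k}$ is continuous and decays exponentially at both ends. Let $\psi_k$ be the convolution of $\ell_k$ with the probability density proportional to $e^{\delta\ell_k}$. Then $\psi_k-\ell_k$ is bounded and $-\psi_k''$ is a positive multiple of $e^{\delta\ell_k}$. Put $\psi_0=0$, $\psi_n=\ell_n$ and
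$$\psi_k^\pm=\psi_k\pm Ck(2n-k).$$
We have $\delta\psi_k^\pm=\delta\ell_k\mp2C+O(1)$ uniformly on $\R$. For all large $C$, the family $(\psi^+_k)$ is therefore a supersolution and $(\psi_k^-)$ is a subsolution.
\medbreak

\textit{Step 2: regular data.} Suppose in addition that $\ln\rho$ is smooth, that $(\ln\rho)''<0$ and that $\ln\rho-\ell_n$ is bounded. Put $w_0=0$ and $w_n=\ln\rho$, and take $C$ so large that $\psi_n^-\leq w_n\leq\psi_n^+$. The functional
$$\int_{-R}^R\Big(\frac12\sum_{k=1}^{n-1}(w_k'-w_{k-1}')^2+\frac12(w_{n-1}')^2+\sum_{k=1}^{n-1}e^{\delta w_k}\Big)dx$$
is convex, continuous and coercive on the set of $w_1,\dots,w_{n-1}\in H^1(-R,R)$ with $w_k(\pm R)=\psi_k(\pm R)$. Hence it has a minimizer. Put $e_k=w_k''+e^{\delta w_k}$ for $0<k<n$ and $e_0=e_n=0$. The Euler--Lagrange equations are $\delta e_k=0$ for $0<k<n$, which forces $e_k=0$. The minimizer is thus a smooth solution of \eqref{TODA}, and Lemma \ref{CONVEX} gives $\psi_k^-\leq w_k\leq\psi_k^+$ on $[-R,R]$.

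It follows that $w_k$ and $w_k''$ are locally bounded uniformly in $R$. Along a subsequence $R\to\infty$, we obtain a smooth solution on $\R$ for which all $w_k-\ell_k$ are bounded. This is a chain with the given data. By Lemma \ref{STRUCT}, \eqref{SYL} and $(\ln\rho)''<0$, we have $\tau_k[\om]>0$ for $k\leq n+1$. Proposition \ref{KARLIN} gives $\om\in\PF_{n+1}$.
\medbreak

\textit{Step 3: general data.} For $j\geq1$, put
$$a_k^j=\Big(1-\frac1{j+k}\Big)\min\{a_k,j\},$$
and define $b_k^j$ in the same way. These numbers are finite, strictly increasing in $k$ and in $j$, and tend to $a_k$ and $b_k$. Let $A_k^j$, $B_k^j$ and $\ell_k^j$ be the associated quantities.

Consider the infimum of the affine majorants of $\ln\rho$ with slope in $[-A_n^j,B_n^j]$. This interval is a compact subset of $(-\kappa_+(\rho),\kappa_-(\rho))$, so the infimum is a concave Lipschitz function at bounded distance from $\ell_n^j$. By Legendre duality, it decreases to $\ln\rho$ away from the endpoints of $J(\rho)$. Let $\ln\rho_j$ be its convolution with a normal density so narrow that the values change by at most $1/j$. Then $\rho_j\to\rho$ a.e., and Step 2 gives a chain $(\tau_k^j)$ with data $(\rho_j,\vec a^j,\vec b^j)$ and $\tau_1^j\in\PF_{n+1}$.

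Fix $i$. By Lemma \ref{LC}, $\ln\rho_j-\ell_n^i$ is bounded above uniformly in large $j$. We compare $(w_k^j)$ with the supersolution from Step 1 for $\vec a^i,\vec b^i$, with a constant $C$ independent of $j$. For $j>i$, the differences tend to $-\infty$ at both ends of $\R$. Lemma \ref{CONVEX} gives
\begin{equation}\label{BAR}
w_k^j\leq\ell_k^i+C_i\qquad\text{for all }k\text{ and all large }j.
\end{equation}
By \eqref{BAR} and \eqref{LIP}, along a subsequence $\tau_k^j$ converges uniformly to an integrable log-concave function $\tau_k$ for each $k<n$. By Lemma \ref{LOWER}, applied between the indices $0$ and $n$, this function is positive on $J(\rho)$. By Lemma \ref{LIMIT}, $(\tau_1,\dots,\tau_{n-1},\rho)$ is a chain. The inequalities \eqref{PF} pass to the limit, so $\tau_1\in\PF_{n+1}$.

It remains to check the rates. By \eqref{BAR}, $\kappa_+(\tau_k)\geq A_k^i$ for every $i$, and so $\kappa_+(\tau_k)\geq a_1+\dots+a_k$. If this sum is finite, then $e^{(a_1+\dots+a_k)x}\tau_k^j(x)$ is nondecreasing for each $j$. The same then holds for the limit, which gives the reverse inequality.
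\end{proof}

\subsection{Characterization}\label{CHAR}

We first express the rates of a chain in terms of its first function.

\begin{lem}\label{REC}
Consider a chain of length $n$ and let $k\leq n$. Let $I\subset J_k$ be an open interval on which $w_1,\dots,w_k$ are $C^2$, and put $u_j=-w_j''$ and $c_j=w_{j-1}'-w_j'$. For $x,y\in I$, define $F_{-1}=0$, $F_0(y,x)=\om(y)$ and
$$F_j(y,x)=\int_y^xu_j(t)F_{j-1}(y,t)\,dt.$$
Then, for $1\leq j\leq k$,
\begin{equation}\label{THREE}
F_j=(\partial_y+c_j(x))F_{j-1}+u_{j-1}(x)F_{j-2}.
\end{equation}
\end{lem}
\begin{proof}
For $j=1$, both sides equal $\om(y)(w_1'(y)-w_1'(x))$. Let $j\geq2$. At $x=y$, we have $F_j=F_{j-1}=0$ and $\partial_yF_{j-1}=-u_{j-1}F_{j-2}$, so \eqref{THREE} holds there. We also have $c_j'=u_j-u_{j-1}$ and, by \eqref{TODA}, $u_{j-1}'=(c_{j-1}-c_j)u_{j-1}$. The $x$-derivative of the right hand side of \eqref{THREE} is therefore
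$$u_jF_{j-1}+u_{j-1}\big((\partial_y+c_{j-1})F_{j-2}+u_{j-2}F_{j-3}-F_{j-1}\big).$$
The expression in parentheses vanishes by induction, which leaves $\partial_xF_j$.
\end{proof}

\begin{lem}\label{PEEL}
The conclusion of Proposition \ref{RATES} holds for the first function of any chain of length $n$.
\end{lem}
\begin{proof}
We apply Lemma \ref{REC} on a half-line $(R,\infty)$ with $R$ large. Since $A_k<\infty$, the functions $u_1,\dots,u_k$ are integrable at infinity and $c_j(x)\to a_j$. In \eqref{THREE}, let $x\to\infty$ along a sequence on which $u_{j-1}(x)\to0$. We obtain $F_j(y,\infty)=(\partial_y+a_j)F_{j-1}(y,\infty)$, and hence
$$(\partial+a_k)\cdots(\partial+a_1)\om(y)=\om(y)\int_{y<t_1<\dots<t_k}u_1(t_1)\cdots u_k(t_k)\,d\vec t\geq0.$$
By \eqref{TODA}, $\kappa_+(u_j)=a_{j+1}-a_j$. Rates add under products. If an integrable function $f\geq0$ has a rate in $[0,\infty]$, then $y\mapsto\int_y^\infty f$ has the same rate. The rate of the right hand side is therefore $a_1+\sum_{j\leq k}(a_{j+1}-a_j)=a_{k+1}$.
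\end{proof}

\begin{prop}\label{START}
Every $\om\in\PF_{n+1}\setminus\EE_n$ starts a chain of length $n$.
\end{prop}
\begin{proof}
Let $\om\in\PF_{n+1}$ and let $\tau_k^\ep=\tau_k[\om_\ep]$ be the chains from Lemma \ref{SMOOTH}.
\medbreak

\textit{Step 1: a limit.} The $\tau_k^\ep$ are unimodal. By Helly's theorem, along a sequence $\ep\to0$ they converge pointwise to functions $\tau_k:\R\to[0,\infty]$, and their modes converge in $[-\infty,\infty]$. We have $\tau_1=\om$ except possibly at the endpoints of $J(\om)$. For $2\leq l\leq n$, Lemma \ref{LOWER} with $i=0$ and $k=1$ gives
$$\min_\pm\tau_l(x\pm h)\leq(2n/h)^{l(l-1)}\,\tau_1(x)^l.$$
Since $\tau_1$ is bounded, $\tau_l$ is infinite at no more than one point, and so agrees a.e. with a log-concave function. Since $\tau_1$ tends to zero at $\pm\infty$, this function is integrable. Hence either $\tau_l\in\PF_2$ or $\tau_l=0$ a.e.

Let $m\leq n$ be maximal such that $\tau_1,\dots,\tau_m\in\PF_2$. By Lemma \ref{LIMIT}, these functions form a chain. If $m=n$, we are done. We assume that $m<n$ and will show that $\om\in\EE_n$.
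\medbreak

\textit{Step 2: the form of $\tau_m$.} Let $x_0\in[-\infty,\infty]$ be the limit of the modes of $\tau_{m+1}^\ep$. By unimodality, $\tau_{m+1}^\ep\to0$ locally uniformly on $\R\setminus\{x_0\}$. By \eqref{TODA}, $w_m$ is then affine on each component of $J_m\setminus\{x_0\}$.

Suppose that $J_m$ has a finite endpoint $r\neq x_0$, say on the right. Then $\tau_m$ jumps at $r$. Choose $y<r<z$ with $y\in J_m$ and $x_0\notin[y,z]$. By Lemma \ref{LC}, the numbers $(w_m^\ep)'(y)$ and the functions $\tau_m^\ep$ are bounded, and $\tau_{m-1}^\ep\tau_{m+1}^\ep\leq1$ on $[y,z]$ for small $\ep$. By \eqref{GRAD}, the $\tau_m^\ep$ are uniformly Lipschitz on $[y,z]$, which contradicts the jump.

Since $\tau_m$ is integrable, we conclude that $x_0$ is finite and that $\tau_m$ is zero or an exponential on each side of $x_0$. A log-concave function of this form is determined up to a constant factor by $x_0$, $A_m$ and $B_m$, and at least one of these two rates is finite.
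\medbreak

\textit{Step 3: identification.} Let $a_1,\dots,a_p$ and $b_1,\dots,b_q$ be the finite rates in the data of $(\tau_1,\dots,\tau_m)$, so that $\max\{p,q\}=m$. Let $\om_\ast$ be a function of finite type with these parameters and this $x_0$. By Example \ref{FT}, on $(x_0,\infty)$ the Wronskian $\tau_k[\om_\ast]$ is not identically zero for $k\leq p$ and vanishes for $k>p$. For $k=p$ it is an exponential, by Abel's identity. The same holds on $(-\infty,x_0)$ with $q$.

Apply Step 1 to $\om_\ast\in\PF_{m+1}$. Since $\om_\ast$ is smooth away from $x_0$, the limits are the functions $\tau_k[\om_\ast]$. Hence $(\tau_k[\om_\ast])_{k=1}^m$ is a chain, and its last function is zero or an exponential on each side of $x_0$. The function $(\partial+a_k)\cdots(\partial+a_1)\om_\ast$ has rate $a_{k+1}$ at $+\infty$ if $0\leq k<p$, and vanishes there if $k=p$. By Lemma \ref{PEEL} and induction on $k$, the chains of $\om_\ast$ and $\om$ have the same rates. By Step 2, their last functions are proportional. After multiplying $\om_\ast$ by a constant, the two chains have the same data. Proposition \ref{COMP} gives $\om=\om_\ast\in\EE_n$.
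\end{proof}

\begin{proof}[Proof of Theorem \ref{PARAM} \& \ref{CRIT}]
By Proposition \ref{START}, every $\om\in\PF_{n+1}\setminus\EE_n$ starts a chain. Lemma \ref{STRUCT} then gives Theorem \ref{PARAM} $i)$ and shows that the map in $ii)$ takes values in $\DD_n$. Proposition \ref{COMP} gives injectivity and $iii)$. A function that starts a chain of length $n$ has $\tau_n[\om]\in\PF_2$, so it does not lie in $\EE_n$. Proposition \ref{EXIST} therefore gives surjectivity. Finally, by Proposition \ref{COMP}, any chain coincides with the chain constructed from its data in Proposition \ref{EXIST}. Its first function thus lies in $\PF_{n+1}$.
\end{proof}

Proposition \ref{RATES} now follows from Lemma \ref{PEEL}. For Corollary \ref{ENTIRE}, note that $f\in\PF_2$ has an entire Laplace transform if and only if $\kappa_\pm(f)=\infty$. For $\om$, this excludes $\EE_n$ and means that all $a_k$ and $b_k$ are infinite. The supports of $\om$ and $\rho$ then agree by Lemma \ref{STRUCT} $ii)$.

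\subsection{Ensembles of derivative type}\label{ENS}

\begin{proof}[Proof of Theorem \ref{LIST}]
By Proposition \ref{FKKTHM}, we have to decide for which $\om\in\PF_{n+1}$ the distributional derivative $\om^{(n)}$ is a locally integrable function, and to check the moments. For a function of finite type $(p,q)$, the first derivative with a jump has order $p+q-1$, and all derivatives decay exponentially. This gives $i)$.

Now let $\om\notin\EE_n$. By Theorem \ref{PARAM} $i)$, $\tau_k[\om_\ep]\to\tau_k$ a.e. for $k\leq n$. Fix $x\in J_n$ at which $w_n$ is differentiable, and apply Lemma \ref{REC} to the chain of $\om_\ep$. By \eqref{THREE}, $F_k^\ep(\cdot,x)=Q_k^\ep(\partial)\om_\ep$ with a monic polynomial $Q_k^\ep$ of degree $k\leq n$. Its coefficients are polynomials in $c_1^\ep(x),\dots,c_k^\ep(x)$ and $u_1^\ep(x),\dots,u_{k-1}^\ep(x)$. By Lemma \ref{LC}, $Q_k^\ep$ converges to a monic polynomial $Q_k$.

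On each side of $x$, the iterated integral $F_k^\ep(\cdot,x)/\om_\ep$ is monotone and has a constant sign independent of $\ep$. Hence $Q_k(\partial)\om$ is a measure of constant sign on each side of $x$, and $F_k^\ep(\cdot,x)$ is bounded in $L^1_{\text{loc}}(\R\setminus\{x\})$. By monotonicity, it is then locally uniformly bounded on $J_1\setminus\{x\}$. Near $x$ we have $\om\in C^{2n-2,1}$. Thus $\om,\dots,\om^{(n)}$ are measures on $\R$ with locally bounded densities on $J_1$. Testing $Q_k(\partial)\om$ against translates of a fixed bump function gives
\begin{equation}\label{TAIL}
|\om^{(k)}|([t,t+1])\leq C\sup_{[t-1,t+2]}\om,\qquad k\leq n,\quad|t|\text{ large},
\end{equation}
so all their moments are finite.

The only possible obstruction is an atom of $\om^{(n)}$ at a finite endpoint $r$ of $J_1$, say the right one. By Lemma \ref{STRUCT}, such an endpoint exists if and only if $a_1=\infty$ and $r_n<\infty$, and then $r_k=r$ for all $k$. By Taylor's formula, there is no atom if and only if
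$$\om(y)=o\big((r-y)^{n-1}\big),\qquad y\uparrow r.$$
We will show that this is equivalent to $\rho(r-)=0$, which is clear for $n=1$. If $\rho(r-)>0$, then Lemma \ref{LOWER} with $h=(r-y)/2$ gives $\om(y)\geq c(r-y)^{n-1}$ near $r$ for some $c>0$. If $\rho(r-)=0$, let $\eta>0$ and choose $y_0\in J_n$ with $\rho\leq\eta^n$ on $(y_0,r)$. For $r'>r$, the functions
$$g_k(y)=k\ln\eta+k(n-k)\ln\frac{\sinh(K(r'-y))}{K},\qquad0\leq k\leq n,$$
form a supersolution on $(y_0,r')$ with $g_n\geq w_n$. For $K$ large, independently of $r'$, we have $g_k(y_0)\geq w_k(y_0)$ for $0<k<n$. Lemma \ref{CONVEX} gives $w_1\leq g_1$. Letting $r'\to r$, we find that $\limsup_{y\uparrow r}\om(y)/(r-y)^{n-1}\leq\eta$. This gives $ii)$.
\medbreak

In the multiplicative setting, write the weight as $x^{-1}\om(\ln x)$. The space in Definition \ref{DT_def} is spanned by the functions $x^{-1}\om^{(k)}(\ln x)$ with $k\leq n$, and the substitution $x=e^y$ preserves the sign of $\Delta$. The moment conditions become $e^{jy}\om^{(k)}(y)\in L^1(\R)$ for $0\leq j,k\leq n$. Under these conditions, Proposition \ref{FKKTHM} applies to $e^{y/2}\om(y)$. Since exponential factors do not affect the sign of any of the determinants, positivity is equivalent to $\om\in\PF_{n+1}$ up to sign. Finally, by \eqref{TAIL} and log-concavity, a function in the additive list satisfies the moment conditions if and only if $\kappa_+(\om)>n$.
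\end{proof}

\end{document}
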